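\documentclass[onecolumn]{IEEEtran}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theo}{Theorem}
\newtheorem{Lem}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\TM}{\mathsf{M}}
\newcommand{\lb}[1]{\mathsf{#1}}

\begin{document}
\title{No Computable Upper Bound Is Tight for the Sum Rate of Multiple Access Channels with Correlated Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Transmissibility of correlated sources over a multiple access channel has been characterized only by $n$-letter expressions. Kang and Ulukus bounded the sum rate by a single-letter expression, and several other necessary conditions have followed. We show that no computable bound can be tight. Fix any pair of sources with rational probabilities that are not conditionally independent given their common part. Then, on certain fixed finite channel alphabets, transmissibility is undecidable and approximating the sum rate is equivalent to the halting problem. Every computable necessary condition accepts an open set of channels over which transmission is impossible. The hypothesis on the sources cannot be removed, since the conditionally independent case has a single-letter solution. The proof rests on a new upper bound, with a matching lower bound, for the sum rate of a family of channels. These bounds relate the sum rate to a problem on permutations that Bowen, Chapman, Lubotzky and Vidick showed to be undecidable.
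\end{abstract}

\section{Introduction}
Two encoders observe the two components of $n$ i.i.d.\ samples of a pair of finite sources $(U,V)$. They use a discrete memoryless multiple access channel $W(y|x_1,x_2)$ $n$ times, and the receiver must recover $(U^n,V^n)$. The sources are \emph{transmissible} if the error probability can be made arbitrarily small. Is there a computable condition on $P_{UV}$ and $W$ that tells us when this is so?

Cover, El Gamal and Salehi \cite{CES} gave an $n$-letter characterization and a single-letter sufficient condition. Dueck \cite{Dueck} showed that the latter is not necessary, and Padakandla \cite{Pad} improved it. On the converse side, Kang and Ulukus \cite{KU05} proved that transmissibility requires
\begin{equation}\label{ku}
H(U,V)\le I(X_1,X_2;Y)\quad\text{for some $(X_1,X_2)$ with}\quad \lambda_2(\tilde P_{X_1X_2})\le\lambda_2(\tilde P_{UV}),
\end{equation}
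where $\tilde P_{UV}=P_U^{-1/2}P_{UV}P_V^{-1/2}$ and $\lambda_2$ is the second singular value. They later added constraints on conditional distributions \cite{KU11}. Further necessary conditions are due to Lapidoth and Wigger \cite{LW}, Lapidoth, Saeedi Bidokhti and Wigger \cite{LSW}, and G\"uler, G\"und\"uz and Yener \cite{GGY}.

In this paper we show that every computable necessary condition leaves a gap. More precisely, we prove a converse that excludes an open set of channels accepted by any given condition of this kind. This holds for each fixed rational source pair, except for those that are conditionally independent given their common part. The exceptional case is the one that goes back to Slepian and Wolf \cite{SW}.

Uncomputability of capacity was known for channels with memory \cite{EP}. Agarwal \cite{Aga} used it to rule out finite-letter formulas for such channels, and asked whether the same happens for memoryless networks on fixed alphabets. We answer the joint source-channel version of that question. Li \cite{Li22} proved that network coding is undecidable; there the network is part of the input and the question is exact solvability. Li also gave first-order descriptions of capacity regions \cite{Li21}. These use auxiliary variables of unbounded cardinality and do not provide algorithms.

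The bound (\ref{ku}) examines one channel use at a time. It does not distinguish a code that correlates its inputs through the same source letter in two channel uses from one that takes a fresh letter each time, although the first code loses output entropy. Our converse accounts for this loss. We design channels on which each input of a good code must essentially copy a fixed number of source letters. Since only $n$ letters are available, they must be reused, and the loss is smallest when the pattern of reuse is described by a tuple of permutations. The sum rate then depends on the best local statistics that permutations of a finite set can have.

These statistics cannot be computed, by the theorem of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV} and Bowen, Chapman and Vidick \cite{BCV}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. We use that theorem without reproving it. Our spectral analysis follows \cite{Wit,KU05}. The step that forces copying is a qualitative version of the Friedgut--Kalai--Naor theorem \cite{FKN}; see also \cite{JOW}. Penalizing the inputs of a multiple access channel through its noise level is an idea used in \cite{LALS}.

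\section{Some Preliminaries}
Logarithms are natural, and source symbols of probability zero are discarded. Let $K$ be the common part of $U$ and $V$, i.e., the finest random variable that is a function of each. Put $H_0=H(U,V|K)$ and define the sum rate
\begin{equation}
R(W)=\sup_n\ \max_{X_1^n\to U^n\to V^n\to X_2^n}\ \frac1n I(X_1^n,X_2^n;Y^n|K^n).
\end{equation}
By Fano's inequality, transmissibility requires $H_0\le R(W)$. When $K$ is constant, $R(W)$ is the quantity bounded in \cite{KU05}.

For achievability, let $S$ be a finite random variable independent of the sources, and take inputs $p(x_1^n|u^n,s)p(x_2^n|v^n,s)$. Let $G(W)$ be the supremum, over $n$ and all such choices, of the smallest of the four numbers
\begin{equation}\label{four}
\begin{aligned}
&\tfrac1n I(X_1^n;Y^n|X_2^n,V^n,S)-H(U|V), &\qquad &\tfrac1n I(X_2^n;Y^n|X_1^n,U^n,S)-H(V|U),\\
&\tfrac1n I(X_1^n,X_2^n;Y^n|K^n,S)-H_0, & &\tfrac1n I(X_1^n,X_2^n;Y^n)-H(U,V).
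\end{aligned}
\end{equation}
The third number shows that $G(W)\le R(W)-H_0$. The coding theorem of \cite{CES}, applied to blocks, reads as follows.

\begin{Lem}[\cite{CES}]\label{ces}
If $G(W)>0$, the sources are transmissible over $W$.
\end{Lem}

\begin{Lem}\label{cont}
If $W(\cdot|x_1,x_2)$ and $W'(\cdot|x_1,x_2)$ are within total variation distance $\xi\le1/2$ for all inputs, then $|R(W)-R(W')|$ and $|G(W)-G(W')|$ are at most $2(h_b(\xi)+\xi\log|\mathcal Y|)$, where $h_b$ is the binary entropy.
\end{Lem}
\begin{proof}
Couple the outputs so that they differ in each position with probability at most $\xi$. By Fano's inequality, any conditional entropy of $Y^n$ changes by at most $n(h_b(\xi)+\xi\log|\mathcal Y|)$. Each mutual information above is a difference of two such entropies.
\end{proof}

We next state the undecidable problem. An \emph{action} of a list of generators is a nonempty finite set $\Omega$ with one permutation for each generator. Every word $w$ in the generators and their inverses then acts on $\Omega$.

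\begin{Lem}[{\cite[Section 7]{BCLV}, \cite{BCV}}]\label{al}
There is an algorithm that, given a Turing machine $\TM$, outputs generators $s_0,\dots,s_{k-1}$ and a Boolean combination $\Theta(x)$ of finitely many conditions of the form $wx=x$, with the following property. The infimum over actions of the fraction of points at which $\Theta$ fails is zero if and only if $\TM$ halts.
\end{Lem}

In the language of \cite{BCLV}, $\Theta$ is the conjunction of the challenges in the support of a subgroup test whose sofic value is $1$ exactly when $\TM$ halts.

To obtain fixed channel alphabets, we need a version in which the number of generators and the word lengths do not depend on $\TM$. Let $\mathcal B$ be the set of elements of length at most $3$ in the free group on $16$ generators, and let $1$ be the empty word. A \emph{type} is a partition of $\mathcal B$. In an action, the type $\tau(x)$ of a point puts $w$ and $w'$ in the same class when $wx=w'x$. For a real function $\ell$ on types, define
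\begin{equation}
\val(\ell)=\inf_{\text{actions}}\ \frac1{|\Omega|}\sum_{x\in\Omega}\ell(\tau(x)).
\end{equation}

\begin{Theo}\label{univ}
There is an algorithm that, given $\TM$ and $j\ge1$, outputs a rational-valued function $\ell_{\TM,j}$ on types with $|\ell_{\TM,j}|\le1/2$, such that $\TM$ halts if and only if $\val(\ell_{\TM,j})\le0$ for every $j$.
\end{Theo}

We defer the proof to the Appendix.

\section{On the Second Singular Value of i.i.d.\ Sequences}\label{spec}
In Sections \ref{spec}--\ref{bound} we fix a source pair with $I(U;V|K)>0$. All constants, including those in $O(\cdot)$, depend only on this pair. Unless we explicitly average over $K^n$, we condition on a value $K^n=k^n$. The source letters are then independent, and letter $u$ has law $P_{UV|k_u}$.

Given $K=k$, the operator $\phi\mapsto\E[\phi(U)|V]$ has the same singular values as $\tilde P_{UV|k}$. The largest is $1$. The others are less than $1$, because no common part remains \cite{Wit}. Let $\lambda\in(0,1)$ be the largest of these other values over all $k$. Let $\mathcal E_k$ be the space of singular functions $\phi(U)$ with singular value $\lambda$ given $K=k$; it may be $\{0\}$.

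Singular values multiply under Kronecker products. Hence, for $(U^n,V^n)$, the value $1$ is simple, the singular functions with value $\lambda$ form the space
\[
\mathcal E=\Big\{\sum_{u=1}^n\phi_u(U_u):\ \phi_u\in\mathcal E_{k_u}\Big\},
\]
and all remaining values are at most a constant $\lambda'<\lambda$. For real random variables with $A\to U^n\to V^n\to B$, we have $\E(A-B)^2\ge\operatorname{Var}A-\operatorname{Var}\E[A|V^n]$. Therefore
\begin{equation}\label{gap}
\E(A-B)^2\ge(1-\lambda^2)\operatorname{Var}A+(\lambda^2-\lambda'^2)\dist(A-\E A,\mathcal E)^2,
\end{equation}
where the distance is in $L^2$.

Among the nonzero functions in the spaces $\mathcal E_k$, choose one that takes the fewest values. Let $\mathcal A$ be its range, and let $\Phi_k$ be the finite set of nonzero functions in $\mathcal E_k$ with values in $\mathcal A$. We call the random variables $\phi(U_u)$, with $\phi\in\Phi_{k_u}$, \emph{elementary}.

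\begin{Theo}\label{rigid}
Let $P^*$ be the law of a random vector each of whose coordinates has the law of a member of some $\Phi_k$. Consider a sequence of triples $(n,k^n,A)$, where the random vectors $A$ are uniformly bounded. Suppose that the law of $A$ tends to $P^*$ in total variation, and that the distance of each coordinate from $\mathcal E$ tends to zero. Then there are vectors $A^*$ of elementary variables with $\Pr(A\ne A^*)\to0$, and eventually $A^*$ has law exactly $P^*$.
\end{Theo}
\begin{proof}
Vectors of elementary variables of a given length have only finitely many possible laws, so the last claim follows from the first. For the first, it suffices to treat one coordinate $A$, and we may pass to subsequences.

Let $\sum_u\phi_u(U_u)$ be the projection of $A$ on $\mathcal E$. It converges in law to $P^*$, whose support is $\mathcal A$. Its summands are independent and centered, and $\|\phi_u\|_\infty=O(\|\phi_u\|_2)$. If $\max_u\|\phi_u\|_2\to0$, Lindeberg's theorem would make $P^*$ Gaussian, which is impossible. We may thus assume that the largest summand $\phi_u$ lies in a fixed $\mathcal E_k$ and converges to some $\phi\ne0$. We may also assume that the sum of the other summands converges in law to some $Z$.

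Now $P^*$ is the law of an independent sum $\phi(U)+Z$, and $\phi$ takes at least $|\mathcal A|$ values. If $Z$ were not constant, the sum would have more than $|\mathcal A|$ support points. So $Z$ is constant. It is zero, being a limit of centered variables that are bounded in $L^2$. Hence $\phi\in\Phi_k$ and $A-\phi(U_u)\to0$ in probability. Both variables lie in the finite set $\mathcal A$ with probability tending to one, which proves the claim.
\end{proof}

Join two members of $\Phi_k$ when they are correlated. Among the connected components of these graphs, over all $k$, choose a largest one, $\{\phi_1,\dots,\phi_r\}$. Let $\mu$ be the law of $(\phi_1(U),\dots,\phi_r(U))$. A \emph{frame} is an $r$-tuple of elementary variables with joint law $\mu$, and its set of entries is a \emph{site}.

The entries of a frame are distinct and connected by correlations. By the maximality of $r$, a site is a whole component belonging to one source letter. Thus different sites span orthogonal subspaces of $L^2$, and the frames on one site differ only in their order. Let $N=N(k^n)$ be the number of sites. There are a constant $\beta>0$ and an integer $d\ge2$ such that
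\begin{equation}
\E N(K^n)=\beta n,\qquad\text{and each source letter carries at most $d$ sites.}
\end{equation}

Let $\sigma$ be the Frobenius norm of the covariance matrix of $\mu$. For frames $f,f'$, define
\[
[f,f']=\sigma^{-1}\sum_{l=1}^r f_l\otimes f'_l\ \in L^2\otimes L^2 .
\]
These are unit vectors, and those belonging to different ordered pairs of sites are orthogonal. Their inner products take finitely many values, so two of them are either equal or at distance at least a constant $\zeta\in(0,1]$. For a frame $f$ on a site $y$, the tensor $\Pi_y=[f,f]$ depends only on $y$. Viewed as an operator, it is positive semidefinite.

\section{A Tiling Problem}
In this section we express $\val(\ell)$ through a quadratic form in the tensors $[f,f']$.

Let $\Lambda$ be a set of \emph{slots}, consisting of $w^-$ and $w^+$ for each $w\in\mathcal B$, and $d-2$ spare slots. Choose positive rational weights $\alpha_p$, $p\in\Lambda$, such that the multisets of slots of total weight $1$ are exactly the following:
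\begin{equation}\label{kinds}
\text{one spare slot;}\qquad\text{every $w^-$ once;}\qquad\text{every $w^+$ once.}
\end{equation}
To do so, impose the equations in (\ref{kinds}) and take the $\alpha_{w^\pm}$ generic and close to $1/|\mathcal B|$. Only finitely many other multisets can have weight $1$, and each would impose a further nontrivial linear equation. Note that $\sum_p\alpha_p=d$.

Number by $t=1,\dots,t_0$ the pairs $(g,w)$ such that $g$ is a generator or $1$, and $w,gw\in\mathcal B$. With $\mathbf e_p$ the standard basis of $\mathbb R^\Lambda$, put
\begin{equation}
E_t=\mathbf e_{w^-}\mathbf e_{(gw)^+}^T-\mathbf e_{1^-}\mathbf e_{g^+}^T,\qquad
C=\operatorname{diag}(\alpha)+\sum_{t=1}^{t_0}\eta^t(E_t+E_t^T).
\end{equation}
Here $0<\eta\le\zeta/8$ is rational and small enough that $C$ is positive definite.

A type $\tau$ induces a partition of $\Lambda$: use $\tau$ on the negative slots, use it separately on the positive slots, and leave each spare slot alone. A \emph{tile} of type $\tau$ is a family $A=(A_p)_{p\in\Lambda}$ of frames that is constant on each class and puts different classes on different sites. Its tensor is
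\[
M=\sum_{p,p'}C_{pp'}[A_p,A_{p'}].
\]
The norm $\|M\|$ depends only on $\tau$. Let $c_1>0$ be the least eigenvalue of $C$. Then $M\succeq c_1\Pi_y$ for each site $y$ of the tile. So, for two tiles,
\begin{equation}\label{share}
\langle M,M'\rangle\ge c_1^2\ \text{ if they share a site},\qquad \langle M,M'\rangle=0\ \text{ otherwise}.
\end{equation}
The \emph{defect} of a finite list of tiles is $\Delta=\|\sum_iM_i-\sum_y\Pi_y\|^2$, where $y$ runs over all $N$ sites.

\begin{Theo}\label{tile}
\begin{enumerate}
\item Given an action on $\Omega$ and a set of $d|\Omega|$ sites, there are tiles of types $\tau(x)$, $x\in\Omega$, on these sites whose tensors add up to the sum of $\Pi_y$ over these sites. Each site is used by at most $|\mathcal B|$ tiles.
\item There is a rational constant $\theta>0$ such that, for every $\ell$ with $|\ell|\le1$ and every list of tiles with types $\tau_i$,
\begin{equation}\label{sound}
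\Delta+\theta\sum_i\ell(\tau_i)\ge\frac{\theta N}{d}\val(\ell).
\end{equation}
\end{enumerate}
\end{Theo}
\begin{proof}
For part 1, fix one frame on each site. Assign to each $x\in\Omega$ two sites, with frames $f_x^-$ and $f_x^+$, and $d-2$ further sites for its spare slots. Tile $x$ puts $f^\pm_{wx}$ in slot $w^\pm$. Every site receives total weight $1$. The contribution of each $E_t$ vanishes, since $\sum_x[f^-_{wx},f^+_{gwx}]=\sum_x[f^-_x,f^+_{gx}]$. The same holds for $E_t^T$.

For part 2, decompose $\sum_iM_i-\sum_y\Pi_y$ into orthogonal blocks indexed by ordered pairs of sites. Let the \emph{load} $L_y$ be the total weight of the slots placed on $y$. The off-diagonal entries of $C$ join slots of opposite sign, which a tile puts on different sites. Hence the block $(y,y)$ is $(L_y-1)\Pi_y$.

Call $y$ \emph{regular} if $L_y=1$. Loads are multiples of a fixed rational number, so $1+L_y=O((L_y-1)^2)$ on all other sites. Those sites therefore hold $O(\Delta)$ slots in total. Summing the loads also shows that the number of tiles is $N/d+O(\Delta)$.

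Write $x[p]$ for the site on which tile $x$ puts slot $p$. Let $y$ be a regular site holding a negative slot. By (\ref{kinds}), for each $w$ there is exactly one tile $x_w$ with $x_w[w^-]=y$. Call $y$ \emph{consistent} if
\begin{equation}\label{cons}
x_w[(gw)^+]=x_1[g^+]\qquad\text{for all numbered pairs $(g,w)$.}
\end{equation}
For $y'\ne y$, the block $(y,y')$ has the form $\sum_t\eta^t(D_t-D'_t)$. Here $D_t$ is a tensor $[f,f']$ if $x_w[(gw)^+]=y'$, and is zero otherwise. Similarly, $D'_t$ is such a tensor if $x_1[g^+]=y'$, and is zero otherwise.

If $y$ is not consistent, one of these blocks has a nonzero term. The first nonzero term has norm at least $\eta^t\zeta$, and the later ones add up to at most $2\eta^{t+1}/(1-\eta)\le\eta^t\zeta/2$. The block thus has norm at least $\eta^{t_0}\zeta/2$. So there are $O(\Delta)$ inconsistent sites, each holding $|\mathcal B|$ slots.

Call a tile \emph{good} if all its sites are regular and its negative slots lie on consistent sites. All but $O(\Delta)$ tiles are good. For good $x$ and $w\in\mathcal B$, let $w*x$ be the unique tile with $(w*x)[1^-]=x[w^-]$. Then $1*x=x$, and each map $x\mapsto w*x$ is injective. If $x$ and $w*x$ are good and $(g,w)$ is a numbered pair, (\ref{cons}) gives
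\[
(g*(w*x))[1^+]=(w*x)[g^+]=x[(gw)^+]=((gw)*x)[1^+].
\]
This site is regular and holds only one slot $1^+$. Hence $g*(w*x)=(gw)*x$.

For each generator $g$, extend $x\mapsto g*x$ to a permutation of the list of tiles. By injectivity, all but $O(\Delta)$ tiles $x$ are good and have $w*x$ good for every $w\in\mathcal B$. For these, induction on the length of $w$ gives $wx=w*x$; for an inverse letter, use $g*((g^{-1}w)*x)=w*x$. Moreover, $w*x=w'*x$ if and only if $x[w^-]=x[w'^-]$. So the type of $x$ in this action equals its type as a tile. It follows that $\sum_i\ell(\tau_i)\ge(N/d)\val(\ell)-O(\Delta)$, which gives (\ref{sound}) for small $\theta$.
\end{proof}

For a tile of type $\tau$, put $e(\tau)=\|M\|^2-2d+\theta\ell(\tau)$. Since $\langle M,\sum_y\Pi_y\rangle=d$, expanding the defect gives
\begin{equation}\label{expand}
2\sum_{i<j}\langle M_i,M_j\rangle+\sum_ie(\tau_i)=\Delta+\theta\sum_i\ell(\tau_i)-N.
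\end{equation}
We now build a channel in which the first sum appears as a loss of output entropy and the second as a cost.

\section{A Family of Channels}
The channel $W_{\ell,\epsilon,\delta}$ depends on a function $\ell$ with $|\ell|\le1$ and on numbers $0<\epsilon\le\epsilon_0$ and $0<\delta\le\epsilon^5$, where $\epsilon_0$ is a sufficiently small constant. Its alphabets do not depend on these parameters. Write
\[
\omega=\delta^2\epsilon^4/4,\qquad h_0=\min\{H(U|K),H(V|K)\}>0.
\]

The inputs are $x_1=(\tau,a,j_1,z_1)$ and $x_2=(\tau',b,j_2,z_2)$. Each of $\tau,\tau'$ is a type or the symbol ``blank''. If $\tau$ is a type, $a\in(\operatorname{supp}\mu)^\Lambda$ is constant on its classes. If $\tau$ is blank, $a=0$, and we set $e(\tau)=0$. The vector $b$ has the same length as $a$. Its entries lie in the finite set consisting of $0$ and all values of $\E[\phi(U)|V]$, $\phi\in\bigcup_k\Phi_k$. The output is $Y=(\tilde T,J,Z)$, and its three parts are independent given the inputs.

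\emph{The output $\tilde T$} is a weak and rarely available view of $a$. Form $\hat a$ by keeping $a_p$ on one fixed representative of each class of $\tau$, and filling all other slots with independent samples from $\mu$. For a blank, fill every slot in this way. Fix a finitely supported, centered law $\nu$ with covariance $\sigma^{-1}C\otimes I_r$.

With probability $\epsilon^5$, let $T=\hat a$. Otherwise, let $T$ take the value $t$ with probability $\nu(t)(1+\epsilon\langle t,a\rangle)$. The two cases use disjoint output symbols. Finally, $\tilde T$ equals $T$ with probability $\delta$, and is erased otherwise. Put
\[
Q=\epsilon^5\mu^\Lambda+(1-\epsilon^5)\nu,
\]
and let $\tilde Q$ be its erased version. Note that $D(P_{T|\tau,a}\|Q)=O(1)$.

\emph{The output $J$} supplies the rate needed for the common part. Here $j_1,j_2\in\{1,\dots,J_0\}$. If $j_1=j_2$, then $J=j_1$ with probability $\gamma$. In all other cases $J$ is erased. We choose $\gamma$ and $J_0$ with the help of the next two lemmas.

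\begin{Lem}[\cite{AG}]\label{hyp}
If a finite pair $(U,V)$ has no common part, there is $\rho\in(1,2)$ such that $\E[f(U)g(V)]\le\|f\|_2\|g\|_\rho$ for all $f,g$. If this inequality holds for several pairs, it holds for their independent product.
\end{Lem}

\begin{Lem}\label{common}
There is an integer constant $c_2$, independent of $J_0$ and of $\gamma\le1/2$, such that $J_1\to U^n\to V^n\to J_2$ implies
\[
I(J_1,J_2;J|K^n=k^n)\le c_2\gamma\Pr(J_1\ne J_2|K^n=k^n).
\]
\end{Lem}
\begin{proof}
Let $\pi_j=\Pr(J_1=J_2=j)$, $\pi=\sum_j\pi_j$ and $\psi(x)=-x\log x$. Apply Lemma \ref{hyp} to $\Pr(J_1=j|U^n)$ and $\Pr(J_2=j|V^n)$ in both orders, and take the geometric mean. For a constant $\chi>0$, this gives
\[
\pi_j+\chi\psi(\pi_j)\le\pi_j^{1-\chi}\le\sqrt{\Pr(J_1=j)\Pr(J_2=j)}.
\]
Summing over $j$ yields $\sum_j\psi(\pi_j)\le(1-\pi)/\chi$. The mutual information equals $\gamma\sum_j\psi(\pi_j)+\psi(1-\gamma\pi)-\pi\psi(1-\gamma)$. Since $\psi(1-\gamma\pi)\le\psi(1-\gamma)\le\gamma$, it is at most $\gamma(1+1/\chi)(1-\pi)$.
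\end{proof}

Fix a rational $\gamma\in(0,1/2]$ with $c_2\gamma\le h_0/4$, and then $J_0$ with $\gamma\log J_0\ge H(K)$.

\emph{The output $Z$} supplies almost all the remaining rate, and its noise charges a cost. Define
\begin{align}
c_0(a,b)&=|a-b|^2-(1-\lambda^2)|a|^2,\\
c(x_1,x_2)&=\delta\big(\epsilon^6c_0(a,b)+\mathbf 1\{\tau\ne\tau'\}\big)+\omega\,(e(\tau)+\beta).
\end{align}
Fix an integer $q$ with $\log q\ge2H_0$. For $z_1,z_2\in\mathbb Z_q$, let $Z$ be $z_1+z_2$ plus a noise on $\mathbb Z_q$ with entropy
\begin{equation}\label{noise}
\log q-H_0+c(x_1,x_2)+\delta D(P_{T|\tau,a}\|Q)+c_2\gamma\mathbf 1\{j_1\ne j_2\}.
\end{equation}
For small $\epsilon_0$, the sum of the last three terms has absolute value at most $h_0/2$, so (\ref{noise}) lies in $(0,\log q)$. The noise law is the unique mixture of the point mass at $0$ and the uniform law that has this entropy. It does not depend on $z_1,z_2$.

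For given inputs and $k^n$, define the \emph{loss}
\begin{equation}
\mathcal L=D(P_{\tilde T^n}\|\tilde Q^n)+\sum_{i=1}^n\E\,c(X_{1i},X_{2i}).
\end{equation}
With $X=(X_1,X_2)$, we have
\begin{align*}
I(X^n;Y^n)&\le I(X^n;\tilde T^n)+\sum_iI(X_i;J_i)+\sum_i\big(\log q-H(Z_i|X_i)\big),\\
I(X^n;\tilde T^n)&=\sum_i\delta\,\E D(P_{T|\tau_i,A_i}\|Q)-D(P_{\tilde T^n}\|\tilde Q^n).
\end{align*}
Therefore Lemma \ref{common} and (\ref{noise}) give
\begin{equation}\label{loss}
I(X^n;Y^n|K^n=k^n)\le nH_0-\mathcal L.
\end{equation}
If $\mathcal I$ is the random set of positions at which $\tilde T$ is not erased, then
\begin{equation}\label{erase}
D(P_{\tilde T^n}\|\tilde Q^n)=\E_{\mathcal I}\,D(P_{T_{\mathcal I}}\|Q^{\mathcal I}).
\end{equation}

\section{A New Upper Bound}\label{bound}
Call an input $(\tau,A)$ \emph{ideal} if $\tau$ is deterministic and one of two cases holds. Either $\tau$ is blank, in which case we put $M=0$, or $A$ is a tile of type $\tau$ whose frames on different classes are independent. Let $\mu_\tau$ be the resulting law of $A$. It is centered, and an ideal input gives $T$ the law $Q$.

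We need two lemmas. The first evaluates the dependence between two ideal channel uses. The second shows that a channel use with a small single-letter loss is nearly ideal.

\begin{Lem}\label{pair}
For two channel uses with ideal inputs, $I(T;T')=\frac12\epsilon^4\langle M,M'\rangle+O(\epsilon^5)$.
\end{Lem}
\begin{proof}
The cases in which at least one output is $\hat a$ contribute $O(\epsilon^5)$. In the remaining case, the outputs have marginals $\nu$ and joint law $\nu(t)\nu(t')(1+\epsilon^2t^T\Sigma t')$, where $\Sigma=\E[AA'^T]$. By Taylor expansion, their mutual information is $\frac12\epsilon^4\operatorname{tr}(\Gamma\Sigma\Gamma\Sigma^T)+O(\epsilon^6)$, where $\Gamma=\sigma^{-1}C\otimes I_r$. This trace is $\langle M,M'\rangle$.
\end{proof}

\begin{Lem}\label{single}
For $(\tau,A)\to U^n\to V^n\to(\tau',B)$, let
\[
F=D(P_T\|Q)+\epsilon^6\,\E c_0(A,B)+\Pr(\tau\ne\tau').
\]
Then $F\ge0$. For each $\epsilon$ and $\xi>0$ there is $F_0>0$, independent of $n$ and $k^n$, such that if $F<F_0$, then $(\tau,A)$ equals an ideal input with probability at least $1-\xi$.
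\end{Lem}
\begin{proof}
Let $\pi=\Pr(\tau\ne\tau')$ and $D_0=D(P_{\hat A}\|\mu^\Lambda)$, so that $D(P_T\|Q)\ge\epsilon^5D_0$. Let $\tau^*$ be the most likely value of $\tau$. Apply (\ref{gap}) to the indicators that $\tau$ and $\tau'$ take a given value, and sum over the values. This gives
\[
2\pi\ge(1-\lambda^2)\Pr(\tau\ne\tau^*).
\]
On the event $\tau=\tau^*$, the vector $A$ is a fixed function of $\hat A$, and this function maps $\mu^\Lambda$ to $\mu_{\tau^*}$. By Pinsker's inequality, the law of $A$ is within $O(\pi+\sqrt{D_0})$ of $\mu_{\tau^*}$ in total variation. In particular, $|\E A|^2=O(\pi+D_0)$.

Let $D_1$ be the sum of the squared distances from $\mathcal E$ of the coordinates of $A-\E A$. By (\ref{gap}), $\E c_0(A,B)\ge(\lambda^2-\lambda'^2)D_1-|\E A|^2$. For small $\epsilon_0$, it follows that
\[
F\ge\tfrac12(\epsilon^5D_0+\pi)+\epsilon^6(\lambda^2-\lambda'^2)D_1\ge0.
\]

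If the second claim failed, there would be counterexamples with $F\to0$ and a common $\tau^*$. Along them $\pi,D_0,D_1\to0$. This is already a contradiction if $\tau^*$ is blank. Otherwise, Theorem \ref{rigid} gives vectors $A^*$ of elementary variables with law $\mu_{\tau^*}$ and $\Pr(A\ne A^*)\to0$. Each $A^*_p$ is a frame. Frames in different classes are independent, so they lie on different sites. Thus $(\tau^*,A^*)$ is ideal, again a contradiction.
\end{proof}

\begin{Theo}\label{rate}
Let $\kappa=\theta\beta/d$. There are constants $c_3$ and $\epsilon_0$ such that $W=W_{\ell,\epsilon,\delta}$ satisfies
\begin{equation}\label{upper}
R(W)\le H_0-\omega\big(\kappa\val(\ell)-c_3\epsilon\big)
\end{equation}
for each $\epsilon\le\epsilon_0$ and all sufficiently small $\delta$. For each $\epsilon\le\epsilon_0$ and every $\delta\le\epsilon^5$, it satisfies
\begin{equation}\label{lower}
R(W)-H_0\ge G(W)\ge-\omega\big(\kappa\val(\ell)+c_3\epsilon\big).
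\end{equation}
\end{Theo}
\begin{proof}
\emph{Upper bound.} Fix $n$, $k^n$ and arbitrary inputs, and let $F_i$ be the quantity of Lemma \ref{single} at channel use $i$. By subadditivity of entropy, $D(P_{T_{\mathcal I}}\|Q^{\mathcal I})$ is at least $\sum_{i\in\mathcal I}D(P_{T_i}\|Q)$ plus the sum of $I(T_i;T_j)$ over any disjoint pairs in $\mathcal I$.

Let $\mathcal H$ be any graph on the channel uses with maximum degree $O(1)$. As the disjoint pairs, take the isolated edges of the subgraph induced on $\mathcal I$. An edge of $\mathcal H$ is one of these with probability at least $\delta^2(1-O(\delta))$. So (\ref{erase}) gives
\begin{equation}\label{two}
\mathcal L\ge\delta\sum_iF_i+\delta^2(1-O(\delta))\sum_{\{i,j\}\in\mathcal H}I(T_i;T_j)+\omega\sum_i\big(\E e(\tau_i)+\beta\big).
\end{equation}

Choose $\xi\le\epsilon$ so small that changing the law of a pair $(T,T')$ by $2\xi$ in total variation changes $I(T;T')$ by at most $\epsilon^5$. Take $F_0$ from Lemma \ref{single}. Let $e_0$ be a constant bound on $|e|$, and take $\delta$ so small that $\delta F_0\ge\omega e_0$. A channel use with $F_i\ge F_0$ then has $\delta F_i+\omega\E e(\tau_i)\ge0$, and we discard it. To each remaining use, attach the ideal input from Lemma \ref{single}, with type $\tau_i^*$ and tensor $M_i$.

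Fix an integer constant $L\ge e_0/c_1^2$. Call a site \emph{heavy} if more than $L$ of these tiles use it, and call a channel use \emph{crowded} if its tile uses a heavy site. We define $\mathcal H$ in two steps. First, join any two uncrowded uses whose tiles share a site. Second, split the users of each heavy site into groups of sizes between $L+1$ and $2L+1$, and join all pairs within a group. The degree is at most $2L|\Lambda|$.

By Lemma \ref{pair}, each edge contributes at least $\omega(2\langle M_i,M_j\rangle-O(\epsilon))$ to (\ref{two}). Each crowded use has at least $L$ neighbors, all crowded. By (\ref{share}), the sum of $2\langle M_i,M_j\rangle$ over these edges is at least $e_0$ times the number of crowded uses. This offsets their terms $e(\tau_i^*)$. With sums over the remaining uncrowded uses, we obtain
\begin{align*}
\mathcal L/\omega&\ge2\sum_{i<j}\langle M_i,M_j\rangle+\sum_ie(\tau_i^*)+\beta n-O(\epsilon n)\\
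&\ge\frac{\theta N}{d}\val(\ell)-N+\beta n-O(\epsilon n),
\end{align*}
where the second line follows from (\ref{expand}) and (\ref{sound}). Averaging over $K^n$ and using (\ref{loss}) proves (\ref{upper}).

\emph{Lower bound.} Fix an action on $\Omega$ whose average of $\ell$ is at most $\val(\ell)+\epsilon$. Both encoders know $k^n$, and so they know the sites. Put $m=\lfloor N/(d|\Omega|)\rfloor$, and replace $m$ by $0$ if $m<d$. List the sites in the order of their source letters, and deal the first $md|\Omega|$ of them cyclically into $m$ groups. The sites within a group belong to different letters.

Apply part 1 of Theorem \ref{tile} to each group. This gives $m|\Omega|\le n$ ideal inputs, which we assign to different channel uses; the other uses are blank. At most $d^2|\Omega|$ sites are unused, so $\Delta\le d^2|\Omega|$. The second encoder sends $\tau_i'=\tau_i$ and $B_i=\E[A_i|V^n]$, which makes $\E c_0(A_i,B_i)=0$.

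Join two channel uses if their tiles involve a common source letter. This graph has degree $O(1)$. The divergence $D(P_{T_{\mathcal I}}\|Q^{\mathcal I})$ is a sum over the components induced on $\mathcal I$, since different components are independent. A single vertex contributes $0$, and an isolated edge contributes $I(T_i;T_j)$. By convexity, a larger component contributes $O(1)$ per vertex. A given vertex lies in such a component with probability $O(\delta^3)=O(\omega\epsilon)$. Thus Lemma \ref{pair} and (\ref{expand}) give
\[
\mathcal L/\omega\le\Delta+\theta\sum_{\text{tiles}}\ell(\tau_i)-N+\beta n+O(\epsilon n).
\]
For large $n$, averaging over $K^n$ yields $\E\mathcal L\le n\omega(\kappa\val(\ell)+O(\epsilon))$.

To complete the inputs, let $S$ be uniform on $\{1,\dots,J_0\}^n$ and let both encoders send it as their $j$-sequence. Let the sequences $z_1^n,z_2^n$ be uniform and independent of everything else. Then $Z^n$ is uniform and independent of $(\tilde T^n,K^n,S)$. Also, $(S,J^n)$ is independent of the sources and of the other inputs and outputs. The computation leading to (\ref{loss}) now gives the equality
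\[
I(X^n;Y^n|K^n,S)=nH_0-\E\mathcal L.
\]
This bounds the third number in (\ref{four}) as required. The fourth is at least the third, because
\[
I(X^n;Y^n)=n\gamma\log J_0+I(X^n;\tilde T^n,Z^n)\ge nH(K)+I(X^n;Y^n|K^n,S).
\]
The first mutual information in (\ref{four}) is at least the information that $Z^n$ carries about $z_1^n$ given all other inputs. By (\ref{noise}), this is at least $n(H_0-h_0/2)$. Since $H(U|V)=H_0-H(V|K)\le H_0-h_0$, the first number is at least $h_0/2$, and so is the second. For small $\epsilon_0$ this exceeds the right side of (\ref{lower}).
\end{proof}

\section{On Computable Necessary Conditions}
Call a necessary condition for transmissibility \emph{computable} if some algorithm, given a channel with rational entries, halts exactly when the condition is violated. This is a weak requirement.

It is met by $H_0\le\bar R(W)$ whenever $\bar R$ can be approximated from above by an algorithm. It is met by any condition built from non-strict inequalities between finite-letter information expressions, using ``and'', ``or'' and quantifiers over distributions on alphabets of bounded size. Indeed, such a condition says that a nested maximum and minimum of computable continuous functions is nonnegative. It is met by (\ref{ku}), because a violation of either inequality there can be certified on a neighborhood, and the simplex is compact. It is also met by the conjunction of any computable list of such conditions.

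Theorems \ref{univ} and \ref{rate} now give our main result.

\begin{Theo}\label{main}
Let $P_{UV}$ have rational, or more generally computable, entries, and suppose that $I(U;V|K)>0$. There are finite alphabets $\mathcal X_1,\mathcal X_2,\mathcal Y$ such that the following hold for channels on these alphabets.
\begin{enumerate}
\item For every computable necessary condition, there is a nonempty open set of channels on which $R(W)<H_0$, so that transmission is impossible, although every rational channel in the set satisfies the condition.
\item No algorithm decides transmissibility over rational channels, even under the promise that $G(W)>0$ or $R(W)<H_0$.
\item Approximating $R(W)$ to a given accuracy for rational $W$ is Turing equivalent to the halting problem.
\end{enumerate}
\end{Theo}
\begin{proof}
The computable reals form a real closed field. So the singular values are computable, and the function that defines $\mathcal A$ and the law $\nu$ can be chosen computable. The family $W_{\ell,\epsilon,\delta}$ involves finitely many constants, which we build into the algorithm. Its entries can then be computed to any accuracy from $\ell,\epsilon,\delta$.

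Take $\epsilon_0\le1/4$ rational and so small that $\kappa\sqrt\epsilon\ge(c_3+1)\epsilon$ for $\epsilon\le\epsilon_0$. Given $\TM$, run through all $j\ge1$ and all positive rationals $\epsilon\le\epsilon_0$ and $\delta\le\epsilon^5$. For each triple, form $W=W_{\ell,\epsilon,\delta}$ with $\ell=\ell_{\TM,j}-\sqrt\epsilon$. Using Lemma \ref{cont}, list an open ball of channels, with rational center and radius, on which $G$ and $R$ differ from $G(W)$ and $R(W)$ by less than $\omega\epsilon$.

If $\TM$ halts, then always $\val(\ell)\le-\sqrt\epsilon$, and (\ref{lower}) gives $G(W)\ge\omega\epsilon$. So $G>0$ on every listed ball, and by Lemma \ref{ces} the sources are transmissible there. If $\TM$ does not halt, then $\val(\ell_{\TM,j})>0$ for some $j$. For this $j$, small $\epsilon$, and then small $\delta$, (\ref{upper}) gives $R(W)\le H_0-\omega\epsilon$. So $R<H_0$ throughout some listed ball.

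Suppose that part 1 fails for some condition. Search in parallel for a violation among all rational channels in all listed balls. The search succeeds exactly when $\TM$ does not halt. Running it alongside $\TM$ decides the halting problem, a contradiction. For part 2, search instead for a center that the supposed algorithm declares non-transmissible. For part 3, use the approximations to search for a center with $R<H_0$. Conversely, $R(W)$ is the supremum of a sequence computable from $W$, so a halting oracle approximates it.
\end{proof}

The hypothesis $I(U;V|K)>0$ is sharp. If $I(U;V|K)=0$, consider the single-letter conditions of \cite{SW}: for some $X_1\to S\to X_2$,
\begin{align*}
H(U|K)&\le I(X_1;Y|X_2,S),& H(V|K)&\le I(X_2;Y|X_1,S),\\
H_0&\le I(X_1,X_2;Y|S),& H(U,V)&\le I(X_1,X_2;Y).
\end{align*}
They are necessary by the usual converse, with $S$ consisting of $K^n$ and a time index. With strict inequalities they are sufficient, by Lemma \ref{ces} with $n=1$ and inputs independent of the sources.

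\section{Some Simple Examples}
A binary pair satisfies $I(U;V|K)>0$ unless $U$ and $V$ are independent or determine each other. In particular, Theorem \ref{main} applies to all three sources considered in \cite{KU05}. The first of these is a pair of uniform signs that agree with probability $2/3$. For it, $\lambda=1/3$ and the elementary variables are $\pm U_u$. Each letter carries one site with two frames, so $\beta=1$, and we may take $d=2$ and $J_0=1$.

Next, take $m$ independent copies of this source and $m$ parallel copies of a channel $W$. The $n$-letter maximum in the definition of $R$, before division by $n$, is superadditive. So the sum rate of the new pair is $mR(W)$. An approximation to it within a fixed additive error would, after division by $m$, approximate $R(W)$ arbitrarily well. Hence, when the source is also part of the input, the gap between the sum rate and any computable upper bound on it is unbounded.

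Finally, let $U=(K,U')$ and $V=(K,V')$, where $K$ is a uniform bit and $(U',V')$ is an independent pair of uniform signs with rational correlation in $[0,1)$. The problem has a single-letter solution when the correlation is zero, and is undecidable for every other value.

\section{Conclusion}
We determined the sum rate of a family of multiple access channels up to the order at which the reuse of source letters matters. This showed that neither the bound of \cite{KU05} nor any computable refinement of it is tight, unless the sources are conditionally independent given their common part. The alphabets in our construction are fixed but very large. We do not know whether the sum rate is computable for binary channels, or whether a single rational channel can have a sum rate that is not a computable number.

\appendix[Proof of Theorem \ref{univ}]
We give a fixed set of local rules that executes a program encoded by an integer $L$, and we select $L$ through the frequencies of two marks. Grids and counters of this kind are standard in the theory of tilings; see, e.g., \cite{Rob}. A reduction to fixed size for quantum correlations, by other means, is in \cite{FMS}.

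Four of the generators are called $h,v,g,p$. Each of the other twelve stores one bit at each point, namely whether it moves that point. These bits form the binary labels $\lb{col},\lb{row},\lb{diag},\lb{alt},\lb{carry},\lb{flag}$ and two octal labels $\lb{dig},\lb{op}$. Any labeled action of $h,v,g,p$ on $\Omega$ can be realized in this way on $\Omega\times\{0,1\}$. The values $0,\dots,7$ of $\lb{op}$ are the instructions
\[
1,\quad h,\quad h^{-1},\quad g,\quad g^{-1},\quad \mathrm{EQ},\quad \mathrm{NE},\quad \mathrm{END}.
\]
Let $o(x)$ be the word named by $\lb{op}(x)$, with $o(x)=1$ for the last three. The rules at a point $x$ are as follows.
\begin{enumerate}
\item $hvx=vhx$ and $gvx=vgx$. The labels $\lb{row}$ and $\lb{diag}$ agree at $x$ and $gx$.
\item $\lb{col}(vx)=\lb{col}(x)$, $\lb{row}(hx)=\lb{row}(x)$ and $\lb{diag}(hvx)=\lb{diag}(x)$. Moreover,
\[
\lb{col}(x)+\lb{row}(x)+\lb{diag}(x)\ne2,\qquad \lb{alt}(hx)-\lb{alt}(x)=\lb{diag}(x)-\lb{col}(x).
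\]
\item If $\lb{col}(x)=1$, then $\lb{dig}(x)=0$. If $\lb{row}(x)=1$, then $\lb{carry}(x)=1$. If $\lb{row}(vx)=0$, then $\lb{carry}(vx)=\mathbf 1\{\lb{dig}(x)+\lb{carry}(x)=8\}$. If $\lb{col}(hx)=0$, then $\lb{dig}(hx)=\lb{dig}(x)+\lb{carry}(x)\bmod8$. If $\lb{col}(hx)=1$, then $\lb{op}(x)=\lb{dig}(x)$. Always $\lb{op}(hx)=\lb{op}(x)$.
\item If $\lb{row}(x)=1$, then $px=x$. If $\lb{row}(vx)=0$, then $pvx=v\,o(x)\,px$.
\item This rule applies only if $\lb{col}(x)=1$. If $\lb{row}(x)=1$, then $\lb{flag}(x)=0$. If $\lb{op}(x)=\mathrm{END}$, then $\lb{flag}(x)=1$. If $\lb{row}(vx)=0$, then
\[
\lb{flag}(vx)=\begin{cases}0,&\lb{op}(x)=\mathrm{END},\\ 1,&\lb{op}(x)=\mathrm{EQ}\text{ and }px=x,\text{ or }\lb{op}(x)=\mathrm{NE}\text{ and }px\ne x,\\ \lb{flag}(x),&\text{otherwise.}\end{cases}
\]
\end{enumerate}
Only words of length at most $3$ occur, so $\tau(x)$ determines whether the rules hold at $x$. A \emph{corner} is a point with $\lb{col}=\lb{row}=1$.

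Given $\TM$, write the formula $\Theta$ of Lemma \ref{al} as a nonempty conjunction of clauses, each a disjunction of conditions $wx=x$ or $wx\ne x$. Replace each $s_i$ by $h^{-i}gh^i$. Form a program that starts with $k$ instructions $1$ and then treats the clauses in turn. For each condition in a clause, it spells $w$ from right to left, issues EQ or NE as appropriate, and spells $w^{-1}$ in the same way. Each clause finishes with END.

Let $L-1$ be the integer whose octal digits, starting from the least significant, form this program. Then $L$ is at least the length of the program, and $L>k$. Define
\begin{equation}
q_L(x)=\lb{col}(x)\lb{row}(x)-\frac2L\lb{col}(x)+\frac1{L^2},\qquad
\ell_{\TM,j}=\frac14\Big(\mathbf 1\{\text{a rule fails}\}+\frac{q_L}{j}\Big).
\end{equation}
Since $|q_L|\le1$, we have $|\ell_{\TM,j}|\le1/2$.

\emph{Suppose that $\TM$ halts.} Take an action of $s_0,\dots,s_{k-1}$ on a set $\Omega_0$ in which $\Theta$ fails on an arbitrarily small fraction of points. Put $s_i=1$ for $k\le i<L$. On the triples $(x,i,t)\in\Omega_0\times\mathbb Z_L^2$, with $0\le i,t<L$, let $h$ increment $i$, let $v$ increment $t$, and let $g(x,i,t)=(s_ix,i,t)$.

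The marks $\lb{col},\lb{row},\lb{diag}$ indicate $i=0$, $t=0$ and $i=t$, respectively. Put $\lb{alt}=0$ exactly when $1\le i\le t$. Let $\lb{dig}$ and $\lb{op}$ be digit $t$ of $i$ and of $L-1$, respectively. Put $\lb{carry}=1$ exactly when all lower digits of $i$ are $7$. On row $t$, let $p$ act as the product $w_t=o_{t-1}\cdots o_0$ of the first $t$ instructions. Define $\lb{flag}$ on $i=0$ by the recursion in rule 5, and set it to $0$ elsewhere.

On the corners, $h^{-i}gh^i$ acts as $s_i$. Hence every rule holds, except that the requirement at END can fail over points of $\Omega_0$ where $\Theta$ fails. The average of $q_L$ is zero. So $\val(\ell_{\TM,j})\le0$ for all $j$.

\emph{Suppose conversely that $\val(\ell_{\TM,j})\le0$ for all $j$.} Choose actions $\Omega_j$ on which the average of $4\ell_{\TM,j}$ is at most $1/j^2$. The fraction of points where a rule fails tends to zero, and the average of $q_L$ is at most $1/j$.

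For uniform $x\in\Omega_j$, label $(i,t)\in\mathbb Z^2$ by the labels of $h^iv^tx$. Along a subsequence, these random labelings converge in law. The limit obeys rule 2 everywhere. It is translation invariant, because $h$ and $v$ preserve the uniform measure and commute outside a vanishing fraction of points.

In the limit, the marks $\lb{col},\lb{row},\lb{diag}$ occupy $\{i\in I_1\}$, $\{t\in I_2\}$ and $\{i-t\in I_3\}$ for some sets $I_1,I_2,I_3\subset\mathbb Z$. By invariance, $|I_1|=1$ has probability zero. If $|I_1|\ge2$, the equation for $\lb{alt}$ forces $I_3\ne\emptyset$. Some point then has two marks, and so is a corner. Translate it to the origin.

Any two marks imply the third. Applied at $(i,0)$ and $(i,i)$, this gives $I_1=I_2=I_3$. Applied at $(i,t)$, it shows that this set is closed under subtraction. So it equals $m\mathbb Z$ for some $m\ge1$. Put $m=\infty$ if $I_1$ is empty. The marked columns have density $1/m$ and the corners have density $1/m^2$. By invariance,
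\[
0\ge\E q_L=\E\Big(\frac1m-\frac1L\Big)^2,
\]
and therefore $m=L$ almost surely.

Return to $\Omega_j$, and fix a radius $\rho$ that is large in terms of $L$. Call $x$ \emph{typical} if, at each point $y$ reached from $x$ by a word of length at most $\rho$, the rules hold and the marks at $h^iv^ty$, $|i|,|t|\le\rho$, form a piece of the grid of period $L$. The fraction of typical points tends to $1$, and the fraction of corners tends to $1/L^2$.

Each point $y$ near a typical point has a grid position in $\mathbb Z_L^2$. This position is determined by the labels $\lb{row}$ and $\lb{diag}$ at $y,vy,\dots,v^{L-1}y$. By rule 1, $g$ preserves it, while $h$ adds $(1,0)$. Thus $h^{-i}gh^i$ and its inverse map typical corners to corners. Extend the restriction of $h^{-i}gh^i$ to the typical corners to a permutation $s_i$ of all corners. Outside a vanishing fraction of corners, each word of $\Theta$ has the same effect in these $s_i$ as its translation in $h$ and $g$.

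Let $x$ be a typical corner. By rule 3, the labels $\lb{dig}(h^iv^tx)$, $0\le t<L$, are the digits of $i$ for each $0\le i<L$. So the labels $\lb{op}(v^tx)$ form the program. By rules 1 and 4 and induction on $t$,
\[
pv^tx=v^tw_tx,\qquad 0\le t<L.
\]
Hence $p$ fixes $v^tx$ exactly when $w_t$ fixes $x$. Rule 5 now says that each clause contains a true condition at $x$. Therefore, in the action of the $s_i$ on the corners, $\Theta$ fails on a vanishing fraction of points. By Lemma \ref{al}, $\TM$ halts.\hfill$\blacksquare$

\end{document}
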